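\documentclass[12pt]{article}

\title{Exact speed asymptotics of random walks on groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{natbib}
\bibpunct[ ]{(}{)}{,}{a}{}{,}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\pr}{{\mathbf P}}
\newcommand{\ev}{{\mathbf E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\err}{{\mathcal E}}

\begin{document}
\maketitle

\begin{abstract}
Let $\sqrt n\ll f(n)\ll n$, and suppose that $\liminf f(an)/f(n)>1$ for some integer $a$. We show that some random walk on a finitely generated group has $\ev|X_n|=(1+o(1))f(n)$ if and only if $f$ is asymptotic to a function that preserves the triangle inequality. In particular, the expected distance can grow like a power of $n$ and still halve infinitely often. The statement is false without the assumption on $f(an)/f(n)$.
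\end{abstract}

\section{Introduction}

How far does a random walk on a group travel in $n$ steps? All walks in this paper have a symmetric, finitely supported step distribution, and $|\cdot|$ is the word length defined by its support. A question going back to Vershik asks which functions occur as the speed
$$L(n)=\ev|X_n|.$$
On an infinite group, \cite{LP} proved the lower bound in
$$c\sqrt n\le L(n)\le n.$$

\cite{E} found the intermediate exponents $1-2^{-k}$. \cite{AV} realized, up to a constant factor, every $f$ with
$$a^{3/4}f(n)\le f(an)\le a^\gamma f(n)\qquad(a,n\ge1)$$
for some $\gamma<1$. After work of \cite{B} on upper exponents, \cite{BZ} realized every $f$ for which $f(n)/\sqrt n$ and $n/f(n)$ are nondecreasing, again up to a constant factor. Sharper asymptotics are known in particular groups. For instance, \cite{EZ} prove a law of large numbers for $|X_n|$ on the planar lamplighter group.

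We remove the constant factor and give a condition that is necessary as well as sufficient. Write $f\sim g$ if $f(n)/g(n)\to1$. Call a function $g$ on the nonnegative integers \textbf{metric} if $g(0)=0$, $g(n)>0$ for $n\ge1$, and
\begin{equation}\label{e:metric}
g(a)\le g(b)+g(c)\qquad\text{whenever }|b-c|\le a\le b+c.
\end{equation}
This is the classical condition for $g$ to turn integer-valued metrics into metrics.

\begin{theorem}\label{t:main}
Let $f$ be a positive function with $f(n)/\sqrt n\to\infty$ and $f(n)/n\to0$. Assume that for some integer $a\ge2$,
\begin{equation}\label{e:growth}
\liminf_{n\to\infty}f(an)/f(n)>1.
\end{equation}
The following are equivalent.
\begin{enumerate}[(i)]
\item Some random walk on a finitely generated group has $\ev|X_n|\sim f(n)$.
\item $f\sim g$ for a metric function $g$.
\item Simple random walk on some Cayley graph satisfies $|X_n|/f(n)\to1$ in $L^1$.
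\end{enumerate}
In (iii) the group can be taken residually finite, and the degree of the Cayley graph can be taken to be an absolute constant.
\end{theorem}

This covers every function of Amir and Vir\'ag, and every function of Brieussel and Zheng that is not of order $\sqrt n$ or $n$.

\begin{corollary}\label{c:regular}
If $f(n)/\sqrt n$ and $n/f(n)$ are nondecreasing and unbounded, then simple random walk on some Cayley graph has $\ev|X_n|\sim f(n)$.
\end{corollary}

Examples are $n^\beta$ for $1/2<\beta<1$, $\sqrt n\log\log\log n$ and $n/\log\log n$. Metric functions need not be monotone, so Theorem \ref{t:main} also produces behavior that estimates up to constants cannot detect. It follows from \eqref{e:metric}, as from Lemma 4.1 of \cite{LP}, that asymptotically the speed can drop by at most a factor of two. This factor is attained.

\begin{corollary}\label{c:halving}
For every $\beta\in(1/2,1)$ there is a Cayley graph on which $\ev|X_n|$ is of order $n^\beta$ and
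$$\liminf_{n\to\infty}\frac{\ev|X_{2n}|}{\ev|X_n|}=\frac12 .$$
\end{corollary}

Condition \eqref{e:growth} prevents $f$ from staying at the same order of magnitude over arbitrarily many scales. One might hope to omit it, but on such plateaus the speed obeys a further constraint.

\begin{theorem}\label{t:plateau}
There is a nondecreasing metric function $f$ with $f(n)/\sqrt n\to\infty$ and $f(n)/n\to0$ such that no random walk on a group has $\ev|X_n|\sim f(n)$.
\end{theorem}

Our groups are diagonal products of lamplighter groups in which different generators act at distant places. This framework, and the analysis of the walk by counting crossings, are due to \cite{B} and \cite{BZ}. The use of wreath products and commutators to realize a prescribed length function follows an idea of \cite{OO}, who obtain bi-Lipschitz embeddings. Here no constant may be lost, and the walk on the ambient group has to be controlled too. Theorem \ref{t:plateau} rests on a form of the thermodynamic uncertainty relation; see \cite{DS}, \cite{LGU} and \cite{KS}.

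Section \ref{s:constraints} contains the necessary conditions and the proof of Theorem \ref{t:plateau}. Section \ref{s:blocks} defines the groups, which are assembled from finite blocks. Section \ref{s:walk} studies the walk in one block and gives the lower bound on the speed. Section \ref{s:length} gives the upper bound. In Section \ref{s:choice} we choose the blocks and prove Theorem \ref{t:main} and its corollaries. Section \ref{s:open} lists some open questions.

\subsection{Overview of the proof of Theorem \ref{t:main}}

Let $f$ be metric. Each block is a lamplighter group over a cycle. It is built for a target time $T$, and its task is to have speed about $f(T)$ at time $T$ without ever noticeably exceeding $f$.

Each lamp of the block is divided into cells, and each cell stores a vector. The walk randomizes the coordinates of this vector one at a time. The number of large coordinates therefore grows linearly, and a multiple of it is a clock that reads about $n$ at time $n$. The clock is a norm, so $f$ applied to it is again a norm. This is the main use of \eqref{e:metric}.

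To turn that norm into a word length, we adjoin to each vector a root whose degree is about the norm of the vector. The generators giving access to these roots are placed so far apart that the random walk rarely reaches them. A deliberately chosen word can use them at every step.

Two difficulties remain. When $f$ is close to $\sqrt n$, there are too many lamps for all of them to be typical. However, the path of the lamplighter forces every lamp to cost at most about twelve times the typical amount. We provide a way to write twelve times faster, at a price proportional to the number of lamps that use it. Second, many blocks can have comparable speed at the same time. One word can write in all of them simultaneously, so their costs combine by a maximum instead of a sum.

\section{Constraints on the speed}\label{s:constraints}

\begin{lemma}\label{l:necessary}
For any random walk, the function equal to $0$ at $0$ and to $L(n)+1$ at $n\ge1$ is metric.
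\end{lemma}
\begin{proof}
We may assume $b,c\ge1$ in \eqref{e:metric}. If $a+b+c$ is even, write $a=i+j$, $b=i+l$, $c=j+l$. Take independent $U,V,W$ distributed as $X_i,X_j,X_l$. By symmetry, the expectation of
$$|U^{-1}V|\le|U^{-1}W|+|W^{-1}V|$$
is $L(a)\le L(b)+L(c)$. If $a+b+c$ is odd, apply this to $a-1$ and use $L(a)\le L(a-1)+1$.
\end{proof}

A metric function $f$ is subadditive and satisfies $f(x)\le2f(n)$ for $x\le2n$. For all $x\ge0$ and $n\ge1$ it therefore satisfies
\begin{equation}\label{e:basic}
f(x)\le(x/n+2)f(n),\qquad|f(x)-f(n)|\le f(|x-n|).
\end{equation}
In particular $f(x)/x\le3f(n)/n$ for $x\ge n$. If \eqref{e:growth} also holds, then iterating it gives $\delta\in(0,1)$ and $C_f\ge3$ with
\begin{equation}\label{e:power}
f(x)\le C_f(x/n)^\delta f(n)\qquad(x\le n).
\end{equation}

Nondecreasing subadditive functions satisfy \eqref{e:metric}, and \eqref{e:metric} is preserved by suprema. Here is another source of examples.

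\begin{lemma}\label{l:bump}
Let $\phi$ be $1$-Lipschitz, with $\phi(x)=x$ on $[0,1]$ and $1\le\phi\le2$ on $[1,\infty)$. Then $n\mapsto D\phi(n/m)$ is metric for all $D,m>0$.
\end{lemma}
\begin{proof}
We check \eqref{e:metric} for $\phi$ and real arguments. If $b,c\ge1$, the right side is at least $2$. If, say, $b<1$, then $\phi(a)\le|a-c|+\phi(c)\le\phi(b)+\phi(c)$.
\end{proof}

Let $\tilde X_s$ be the walk run in continuous time at rate one, $p_s$ its law and $H(s)$ its entropy. The next lemma is proved by the change of jump rates familiar from the thermodynamic uncertainty relation.

\begin{lemma}\label{l:tur}
For $0<\theta\le1$ we have $\|p_{(1+\theta)s}-p_s\|_{TV}\le\theta\sqrt{H((1+\theta)s)}$.
\end{lemma}
\begin{proof}
Let $\mu_{xy}$ be the jump rates. Put $q_v=p_{(1+\theta)v}$ and
$$r_v(x,y)=\frac{q_v(x)-q_v(y)}{q_v(x)+q_v(y)}.$$
Consider the chain started at the identity whose rates at time $v$ are $\mu_{xy}(1+\theta r_v(x,y))$. These rates are bounded. Since
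$$q_v(x)(1+\theta r_v(x,y))-q_v(y)(1+\theta r_v(y,x))=(1+\theta)(q_v(x)-q_v(y)),$$
its law at time $v$ is $q_v$. The relative entropy of its path on $[0,s]$ with respect to that of $\tilde X$ is
$$\int_0^s\sum_{x,y}q_v(x)\mu_{xy}\big[(1+\theta r_v)\log(1+\theta r_v)-\theta r_v\big]\,dv .$$
The bracket is at most $\theta^2r_v^2$. Moreover,
\begin{align*}
\sum_{x,y}q_v(x)\mu_{xy}r_v^2
&=\frac12\sum_{x,y}\mu_{xy}\frac{(q_v(x)-q_v(y))^2}{q_v(x)+q_v(y)}\\
&\le\frac12\sum_{x,y}\mu_{xy}(q_v(x)-q_v(y))\log\frac{q_v(x)}{q_v(y)}=H'((1+\theta)v).
\end{align*}
So the relative entropy is at most $\theta^2H((1+\theta)s)$. Now apply Pinsker's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:plateau}]
For a large tenth power $D$, let $m=D^{1.1}$, $T=D^{1.7}$ and
$$f_D(n)=D\min(1,n/m)+D\min(1,(n-T)_+/m).$$
Let $f(n)=\max(n^{0.55},\sup_Df_D(n))$, where $D$ runs over a rapidly increasing sequence. This function is nondecreasing and $o(n)$, and it is metric by Lemma \ref{l:bump}. For each $D$ in the sequence, $f(T)=D$ and $f(T+m)=2D$.

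Suppose that $L\sim f$. At integer times $|\ev|\tilde X_s|-L(s)|\le\sqrt s$, so
\begin{equation}\label{e:jump}
\ev|\tilde X_{T+m}|-\ev|\tilde X_T|\sim D.
\end{equation}
Balls grow at most exponentially, so $H(s)=O(1+\ev|\tilde X_s|)$. By Lemma \ref{l:tur} with $\theta=D^{-0.6}$, we get $\|p_{T+m}-p_T\|_{TV}=O(D^{-0.1})$.

This contradicts \eqref{e:jump} once the variables $|\tilde X_{T+m}|/D$ are known to be uniformly integrable. Let $b=3\sup_{s\le T+m}\ev|\tilde X_s|=O(D)$ and $X^*=\max_{s\le T+m}|\tilde X_s|$. Stopping when the distance first exceeds $2b$ gives
$$\tfrac23\,\pr(X^*>2b)\le\pr(|\tilde X_{T+m}|>b)\le\tfrac13 .$$
The strong Markov property then gives $\pr(X^*>i(2b+1))\le2^{-i}$ for every integer $i\ge1$, as required.
\end{proof}

\section{The blocks}\label{s:blocks}

From now on $f$ is a metric function satisfying the assumptions of Theorem \ref{t:main}. The letters $c,C$ denote positive absolute constants.

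\subsection{Diagonal products}

We multiply in wreath products by the rule $(\phi,a)(\phi',a')=(\phi(\cdot)\phi'(a^{-1}\cdot),aa')$.

Each elementary matrix in $\SL_3(\Z)$ is inverted by a diagonal involution, so it is a product of two involutions. Fix a finite set $\Omega$ of involutions generating $\SL_3(\Z)$. This group is perfect and has property (T). Hence the Cayley graphs of the groups $\SL_3(\Z/2^i)$ with respect to $\Omega$ have a uniform spectral gap; see \cite{Lub}. They therefore have logarithmic diameter and bounded effective resistances. Their orders are $168\cdot256^{i-1}$.

We use a fixed alphabet. It has two \emph{value}, two \emph{index}, two \emph{gate} and two \emph{slow} letters, $|\Omega|$ \emph{cursor} letters, $|\Omega|$ \emph{selector} letters and $24$ \emph{fast} letters. A \textbf{block} consists of
\begin{itemize}
\item a finite group $\Gamma$ generated by involutions $s_i$, one for each letter;
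\item a power of two $k$;
\item \textbf{marks} $p_i\in\Z/k$, one for each letter, at mutual distance at least $2$.
\end{itemize}

Given a family of blocks, let $G$ be the subgroup of $\Z\times\prod(\Gamma\wr\Z/k)$ generated by the following elements. The element $t$ is the unit shift in every factor. The element $\pi_i$ is trivial in $\Z$, and in every block it is the lamp configuration with the single entry $s_i$ at $p_i$. The $\pi_i$ are commuting involutions, and $G$ is residually finite.

We call the $\Z$-coordinate the \textbf{head}. When the head is at $y$, the \textbf{position} of lamp $x\in\Z/k$ is $x-y$. Right multiplication by $\pi_i$, which we call \emph{pressing} the letter, multiplies the lamp in position $p_i$ by $s_i$.

Let $\Pi$ be the group generated by the $\pi_i$ of all letters except the fast ones. Our generating set is
$$\Sigma=\Pi t\Pi\;\cup\;\Pi t^{-1}\Pi\;\cup\bigcup_{i\text{ fast}}\Pi\pi_i ,$$
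and $X_n$ is simple random walk with respect to $\Sigma$. The size $|\Sigma|=2|\Pi|^2+24|\Pi|$ is an absolute constant. A step has the switch-walk-switch form $\pi z\pi'$ with independent factors. Here $\pi,\pi'$ are uniform in $\Pi$, and $z$ equals each of $t,t^{-1}$ with probability
$$\alpha=\frac{|\Pi|}{2|\Pi|+24}.$$
Otherwise $z$ presses a uniformly chosen fast letter.

\subsection{Parameters}

A block depends on $\eps,\zeta\in(0,1/10]$, an integer $J\ge100$ and a large target time $T$. Put $D=f(T)$. By \eqref{e:power} there is $A=A(f,\eps)\ge2$ such that
$$f(n)\le\eps D\ \text{ for }n\le T/A,\qquad f(n)\ge D\ \text{ for }n\ge AT.$$
Let $\sigma=\min_{1\le n\le T/A}f(n)/n$. From \eqref{e:basic} we get
\begin{gather}
\frac D{3T}\le\sigma\le\frac{4AD}T,\qquad f(\lceil x\rceil)\le\sigma x+3\eps D\quad(x\ge0),\label{e:sigma}\\
\sigma n\le f(n)\ \text{ for }n\le T/A,\qquad f(n)\le3\sigma n\ \text{ for }n\ge T/A.\label{e:sigma2}
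\end{gather}

Choose powers of two $1/\eta$, $q$ and $K$, in this order. Each is taken sufficiently large in terms of $f,\eps,\zeta,J$ and the preceding ones, and none depends on $T$. Put $m=\eta^{-12}$ and $B=q^8+1$. We require in particular that
\begin{equation}\label{e:q}
Jm\log q\le\eta q .
\end{equation}
We write $\Psi_0$ for constants depending only on $f,\eps,\zeta,J,\eta,q$, and $\Psi$ for constants that may also depend on $K$. Finally, $T$ is sufficiently large in terms of all of these.

Let $d$ be the power of two for which
$$u:=\sigma d/\alpha\in[q^2,2q^2),$$
and set $k=Kd$. As $T\to\infty$, we have $d\to\infty$ because $D/T\to0$, and $T/d^2\to\infty$ because $D^2/T\to\infty$. So we can choose $F=\SL_3(\Z/2^i)$, of order $M$, such that
\begin{equation}\label{e:Theta}
\Theta:=Mkd/\alpha\qquad\text{satisfies}\qquad\eta^{-4}\le T/\Theta\le256\,\eta^{-4}.
\end{equation}
Then $M\to\infty$ with $T$, and $kMu=\sigma\Theta\le\sigma T$.

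\subsection{The lamp group}

By a norm on an abelian group we mean a symmetric, nonnegative, subadditive function vanishing at $0$.

Let $\Lambda=(\Z/B)^m$, with basis $e_0,\dots,e_{m-1}$ and the convention $e_{j+m}=-e_j$. The involutions $e_j\mapsto e_{-j}$ and $e_j\mapsto e_{1-j}$ generate a dihedral group $Q$ of order $4m$. The $m$-th power of their product is the central element $\iota=-1$. Define
$$\tau(\lambda)=\sum_{j=0}^{m-1}\min(1,|\lambda_j|/q^3),$$
where $|\lambda_j|$ is the distance to $0$ in $\Z/B$, and
$$\|\lambda\|=\frac1{kM}\min\Big(D,\ \min_{\lambda'+\lambda''=\lambda}\big[\sigma\Theta\tau(\lambda')+f(\lceil\Theta\tau(\lambda'')\rceil)\big]\Big).$$
Both $\tau$ and $\lceil\Theta\tau\rceil$ are $Q$-invariant norms. Since $f$ is metric, so is $f(\lceil\Theta\tau\rceil)$, and hence so is $\|\cdot\|$. We have $\|\lambda\|\le u\tau(\lambda)$. By \eqref{e:sigma} and the triangle inequality for $f(\lceil\Theta\tau\rceil)$,
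\begin{equation}\label{e:norm}
0\le\min\big(D,f(\lceil\Theta\tau(\lambda)\rceil)\big)-kM\|\lambda\|\le3\eps D.
\end{equation}

For $\lambda\ne0$, let $\ell(\lambda)$ be the least positive multiple of $24q$ that is at least $\|\lambda\|$. Let $W$ be the finite abelian group obtained from $\Lambda$ by adjoining elements $r_\lambda$, $\lambda\neq0$, with the relations
$$r_{-\lambda}=-r_\lambda,\qquad\ell(\lambda)r_\lambda=\lambda .$$
Since $B$ is odd, this adjoins one root for each pair $\{\lambda,-\lambda\}$. So $\Lambda$ embeds in $W$, and $W/\Lambda$ is the direct sum of the groups $\Z/\ell(\lambda)$ over these pairs. The action of $Q$ extends to $W$ by permuting the roots, and $\iota$ still acts as $-1$. Set
$$\|w\|=\min\Big\{\|\lambda_0\|+\sum|n_\lambda|\ :\ w=\lambda_0+\sum n_\lambda r_\lambda,\ \lambda_0\in\Lambda\Big\},$$
with one term in the sum for each pair. If $w\in\Lambda$, then $\ell(\lambda)$ divides every $n_\lambda$. As $\ell(\lambda)\ge\|\lambda\|$, this $Q$-invariant norm extends the one on $\Lambda$. Clearly $\|r_\lambda\|\le1$.

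Let $Y$ be the smallest group $\SL_3(\Z/2^i)$ with more than $2|\Lambda|$ elements. Its diameter is at most $Cm\log q$. Pick distinct nonidentity elements $y_\lambda,y'_\lambda\in Y$ for $\lambda\ne0$.

An element of $(W\rtimes Q)\wr Y$ consists of \textbf{registers}, indexed by $Y$ and with values in $W\rtimes Q$, and a \textbf{selector} in $Y$. The register with index $1$ is the \textbf{main register}. If its value is $w\kappa$ with $w\in W$ and $\kappa\in Q$, we call $w$ its \textbf{vector}. Let $P$ be the subgroup of $(W\rtimes Q)\wr Y$ generated by the following involutions.
\begin{itemize}
\item The value letters have the single entry $\iota$, respectively $e_0\iota$, in register $1$.
\item The index letters have one of the two generators of $Q$ in register $1$.
\item The selector letters are the images of $\Omega$ in $Y$.
\item The first slow letter has the entry $\iota$ in every register $y_\lambda^{-1}$. The second has the entry $r_\lambda\iota$ in register $y_\lambda^{-1}$, for every $\lambda$.
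\item The fast letters are twelve copies of each of the two elements defined in the same way with $y'_\lambda$ in place of $y_\lambda$.
\end{itemize}
Thus slow letters affect the main register only when the selector is at some $y_\lambda$, and fast letters only when it is at some $y'_\lambda$. Since $\ell(\lambda)\le um+24q$, we have $|P|\le\Psi_0$.

The lamp group is $\Gamma=P\wr F$. Its elements consist of $M$ \textbf{cells} with values in $P$ and a \textbf{cursor} in $F$. The letters of $P$ act on the cell under the cursor. The cursor letters are the images of $\Omega$ in $F$. The gate letters are the images in $F$ of the negatives of the permutation matrices of $(12)$ and $(23)$.

\subsection{The marks}

Starting at $0$, place the cursor marks with gaps $d/\eta$. After a further gap $d/\eta$, place the two value marks $d/q^9$ apart. After a further gap $d$, place the two index marks $d/q^9$ apart. Since $K$ is large, all of these lie in $[0,k/10]$.

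The gate marks are at $k/8$ and $k/8+\Delta$, where $\Delta\in[0.4k,0.45k]$. The selector, slow and fast marks are spread over $[3k/4,7k/8]$ with gaps at least $ck$, and the two kinds of fast letters alternate.

A family of such blocks, each with its own parameters, is \textbf{admissible} if $d/q^9\to\infty$ along the family and the following holds. For each block, with parameters $k,J,\Delta$, any other block with the same $k$ has a gate distance $\Delta'$ with
\begin{equation}\label{e:separated}
|\Delta-\Delta'|\ge k/J.
\end{equation}
In Sections \ref{s:walk} and \ref{s:length} we fix an admissible family.

\section{The walk in one block}\label{s:walk}

A \textbf{trip} of a Markov chain from $x$ to $y$ starts at the first visit to $x$ after the previous trip and ends at the next visit to $y$. The first trip starts at the first visit to $x$. We need a standard renewal estimate.

\begin{lemma}\label{l:trips}
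Let $x\neq y$ be states of a finite irreducible chain, with mean commute time $\mathfrak c$. Suppose that the expected hitting times of $x$ and $y$ from every state are at most $h$. Then the number $N_n$ of trips completed by time $n$ satisfies
$$\|\mathfrak cN_n-n\|_2\le4h+2\sqrt{nh}.$$
\end{lemma}
\begin{proof}
Let $\phi_n\le2h$ be the conditional expected time from $n$ until the next completion. Let $\phi'_n=0$ if a trip is completed at time $n$, in which case $\phi_n=\mathfrak c$, and let $\phi'_n=\phi_n$ otherwise. Then $n+\phi_n-\mathfrak cN_n$ is a martingale with increments $1+\phi'_{n+1}-\phi_n$. The variance of an increment is
$$\ev(\phi'_{n+1})^2-\ev(\phi_n-1)^2\le\ev\phi_{n+1}^2-\ev\phi_n^2+4h.$$
The first $n$ variances sum to at most $4h^2+4nh$, and $|\phi_n-\phi_0|\le2h$.
\end{proof}

Fix a block and a time $n\ge1$. Let $\rho$ be the diameter of the range of the head up to time $n$, so that $\ev\rho^4\le Cn^2$.

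A cell is \textbf{spoiled} if it has received a selector, slow or fast letter, and \textbf{clean} otherwise. For cell $g$ of lamp $x$, let $\lambda_{x,g}\in\Lambda$ be the vector in its main register if the cell is clean, and $0$ if it is spoiled. Write $\tau_{x,g}=\tau(\lambda_{x,g})$. Let $V_x$ be the number of cells that the cursor of lamp $x$ has visited, and $Z_x$ the number of its spoiled cells.

List in order the marks visited by the position of lamp $x$. Let $R_x$ be the number of maximal runs of value marks in this list. During such a run at most one coordinate of one clean cell changes, so
\begin{equation}\label{e:runs}
\sum_g\tau_{x,g}\le R_x.
\end{equation}

\begin{lemma}\label{l:counts}
There is a random variable $\xi\ge1+\rho/k$ with $\|\xi\|_2\le\Psi(1+\sqrt n/k)$ such that, simultaneously for all $x$,
$$R_x\le\frac{8\alpha n}{dk}+\xi,\qquad V_x\le\frac{Cn}{dk}+\xi,\qquad Z_x\le\frac{Cn}{k^2}+\xi .$$
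Moreover, for each $x$,
$$\ev\Big(R_x-(1+C\eta)\frac{\alpha n}{dk}\Big)_+\le\Psi(1+\sqrt n/k).$$
\end{lemma}
\begin{proof}
The head performs a lazy walk on $\Z/k$. Its expected hitting times are at most $Ck^2$, and the commute time between points at distance $j$ is $j(k-j)/\alpha$.

Let $b\in[d,k/2]$ be a power of two. Fix a lamp, a gap of length at least $b$ between consecutive marks, and a direction. There is an arc $[ib/2,(i+1)b/2]$ that the head crosses, in a fixed direction, whenever the lamp crosses the gap in the chosen direction. The commute time between the ends of this arc is at least $bk/(4\alpha)$. There are at most $CK$ such arcs in total. Applying Lemma \ref{l:trips} to each and adding the errors gives a single variable $\xi'$ with $\|\xi'\|_2\le\Psi(1+\sqrt n/k)$ such that every one of these directed crossing numbers is at most $4\alpha n/(bk)+\xi'$.

Each run at the value marks, except possibly the first, is preceded by an inward crossing of one of the two adjacent gaps. These gaps have length at least $d$. Each run at a cursor or gate mark adds at most one visited cell, and the adjacent gaps again have length at least $d$. Each run at a selector, slow or fast mark spoils at most one cell, and the adjacent gaps have length at least $ck$. The first assertion follows with $\xi=C(1+\xi')+\rho/k$.

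For the second assertion, apply Lemma \ref{l:trips} directly to the two gaps next to the value marks, whose lengths are $d=k/K$ and $d/\eta$.
\end{proof}

The next proposition says that $\Theta\tau$ measures time.

\begin{proposition}\label{p:clock}
For $T/A\le n\le AT$ and every lamp $x$,
\begin{equation}\label{e:clock}
\frac1M\sum_g\ev\Big|\frac{\Theta\tau_{x,g}}n-1\Big|\le C\eta .
\end{equation}
Consequently,
\begin{equation}\label{e:clockf}
\frac1M\sum_g\ev\big|f(\lceil\Theta\tau_{x,g}\rceil)-f(n)\big|\le CC_f\eta^\delta f(n).
\end{equation}
\end{proposition}
\begin{proof}
In this range $M/\Psi\le n/k^2\le\Psi M$, and $M$ is as large as we like. By \eqref{e:runs} and Lemma \ref{l:counts}, the average over $g$ of $\Theta\ev\tau_{x,g}/n$ is at most $1+C\eta$. It thus suffices to bound the average of $\ev(1-\Theta\tau_{x,g}/n)_+$.

The expected fraction of spoiled cells is at most $CA\eta^{-4}/K+\Psi/\sqrt M\le\eta$. Fix $g$, and let $\lambda^*$ be the vector of the product of only the value and index letters received by cell $g$. This equals $\lambda_{x,g}$ when the cell is clean. So it is enough to prove
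\begin{equation}\label{e:ideal}
\ev\big(n/\Theta-\tau(\lambda^*)\big)_+\le C\eta n/\Theta .
\end{equation}

\emph{The number of trips.} Consider the pair formed by the position of lamp $x$ and the element $(\text{cursor})^{-1}g$. This is a Markov chain on $\Z/k\times F$ with a symmetric transition matrix whose nonzero entries are at least $c$. Whenever it is at $(p_i,1)$ for a value or index letter $s_i$, cell $g$ receives a uniform element of $\{1,s_i\}$. These elements are independent of each other and of the trajectory of the chain.

Let $p$ be the first index mark and $p'=p-d$ the second value mark. We count trips from $(p,1)$ to $(p',1)$. The commute time is $kM$ times the effective resistance, with the transition probabilities as conductances \citep[Chapter 10]{LPW}. The direct path therefore gives $\mathfrak c\le kMd/\alpha=\Theta$.

Each edge of the Cayley graph of $F$ is realized, between the corresponding points of $\{p\}\times F$, by a path of length at most $Cd/\eta$ through a cursor mark. These paths have bounded overlap. So any two points of $\{p,p'\}\times F$ are at resistance at most $Cd/\eta$, and Lemma \ref{l:trips} applies with
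$$h\le Ck^2+CkMd/\eta\le C\Theta/\eta\le CA\eta^3n .$$
Since $(n/\Theta-N_n)_+\le|\mathfrak cN_n-n|/\Theta$, we get $\ev(n/\Theta-N_n)_+\le\eta n/\Theta$.

\emph{Most trips create a large coordinate.} Call a trip \emph{good} if both of the following hold. From its start, the chain moves $B$ times from one index mark to the other before visiting any other mark. From its end, it does the same at the value marks. By gambler's ruin, each trip is good with probability at least $1-2Bq^{-9}\ge1-C/q$.

In a dihedral group of order $2j$, a product of at least $j$ independent uniform elements, taken alternately from the two generating subgroups, has atoms at most $C/\sqrt j$. Indeed, the edge of the Cayley graph on which the partial product is uniform performs a simple random walk.

Condition on the trajectory and consider a good trip with number $i\le n/\Theta$, $i<N_n$. Both of its stretches of $B$ moves are over by time $n$. Let $\kappa_i$ be the $Q$-part of the product at the end of trip $i$, and define $j_i\in\{0,\dots,m-1\}$ by $\kappa_ie_0=\pm e_{j_i}$.

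Condition on all letters outside the index stretch of trip $i$. This fixes $j_1,\dots,j_{i-1}$. Each value of $j_i$ arises from four values of the product over the stretch. Hence $j_i$ repeats an earlier value with probability at most $Ci/\sqrt m\le CA\eta^2\le\eta$.

Condition instead on all letters outside the value stretch of trip $i$. If the product over that stretch is $(ze_0)\iota^b$, then
$$\lambda^*=\lambda_1\pm ze_{j_i}+(-1)^b\lambda_2,$$
where $\lambda_1,\lambda_2,j_i$ and the sign are fixed. At most $4q^3$ pairs $(z,b)$ give $|\lambda^*_{j_i}|<q^3$. So this event has probability at most $Cq^3/\sqrt B\le C/q$.

Every good trip for which neither failure occurs contributes $1$ to $\tau(\lambda^*)$. Since $1/q\le\eta$ and $n/\Theta\ge1/\eta$, this proves \eqref{e:ideal} and hence \eqref{e:clock}.

Finally, \eqref{e:basic} and \eqref{e:power} give $|f(n')-f(n)|\le C_f(v^\delta+v)f(n)$ with $v=|n'/n-1|$. So \eqref{e:clockf} follows from Jensen's inequality.
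\end{proof}

\begin{proposition}\label{p:lower}
For every block of the family, $\ev|X_T|\ge(1-4\eps)f(T)$.
\end{proposition}
\begin{proof}
For $X\in G$, let $\Phi(X)$ be the sum of the norms of the vectors in the $kM$ main registers of the block. Moving the head does not change $\Phi$. Pressing a letter affects at most one main register. Since the norm is $Q$-invariant, $\Phi$ changes by at most $1$ for a fast letter or the second slow letter, by at most $\|e_0\|\le2/q$ for the second value letter, and not at all for the other letters.

Fast letters commute with $\Pi$. So a product of $N$ elements of $\Sigma$ can be written as $h_0z_1h_1\cdots z_Nh_N$, where $h_i\in\Pi$ and, for $i\ge1$, either $z_i=t^{\pm1}$, or $z_i$ presses a fast letter and $h_i=1$. It follows that
$$\Phi(X)\le(1+2/q)(|X|+1).$$
By \eqref{e:norm} and \eqref{e:clockf}, $\ev\Phi(X_T)\ge(1-3\eps-CC_f\eta^\delta)D$. The claim follows because $\eta$ is small and $q,D$ are large.
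\end{proof}

\section{Word length in the diagonal product}\label{s:length}

We first show how to change one block without touching the others. A word in the letters is \textbf{even} if every letter occurs in it an even number of times. Since $\SL_3(\Z)$ is perfect, every cursor, gate or selector letter equals in $\Gamma$ an even word of length at most $C$. The element $\iota$ of a main register is an even word of length $2m$ in the index letters.

\begin{lemma}\label{l:even}
An element of $[\Gamma,\Gamma]$ represented by a word of length $l$ is also represented by an even word of length at most $l+C|P|$.
\end{lemma}
\begin{proof}
Let $v$ be the product of those letters of $P$ that occur an odd number of times. Multiplying the contents of all cells gives a homomorphism $\Gamma\to P/[P,P]$, which shows that $v\in[P,P]$. So $v^{-1}$ is an even word in the letters of $P$. The shortest such word has length at most $C|P|$, since its prefixes are distinguished by their values and parities. Append $v$ and this word. For each cursor or gate letter occurring an odd number of times, append that letter and an even word equal to it.
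\end{proof}

\begin{lemma}\label{l:pure}
Fix a block, and for each of its lamps an even word of length at most $l$. Then $G$ contains an element of length at most $CJkl$ that has these lamp values, has head $0$, and is trivial in all other blocks.
\end{lemma}
\begin{proof}
Let $s_1,s_2$ be the gate letters, with $p_2=p_1+\Delta$, and let $\gamma=[s_1,s_2]$. We first place $\gamma$ on a set of lamps $U\subset[0,k)$ of diameter less than $k/J$. Write $\pi_i(y)=t^y\pi_it^{-y}$ and
$$b_1=\prod_{x\in U}\pi_1(x-p_1)\,\pi_1(x-p_1-k/2),\qquad b_2=\prod_{x\in U}\pi_2(x-p_2).$$
The commutator $[b_1,b_2]$ has length at most $Ck$. In the given block it equals $\gamma$ on $U$ and is trivial elsewhere.

Consider another block, with parameters $k',\Delta'$. If $k'<k$, then $k'$ divides $k/2$, so $b_1$ is trivial there. Suppose $k'\ge k$. In that block $\pi_1(y)$ and $\pi_2(y')$ commute unless $y-y'\equiv\Delta'\pmod{k'}$. The differences $y-y'$ that occur are at distance less than $k/J$ from $\Delta$ or from $\Delta-k/2$. Those of the second kind lie in $[-0.11k,0]$, so they are not congruent to $\Delta'$. Those of the first kind lie in $[0,0.46k]$. They differ from $\Delta'$ by \eqref{e:separated} if $k'=k$, and because $\Delta'\ge0.8k$ if $k'>k$. So $[b_1,b_2]$ is trivial in every other block.

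By splitting, we can place $\gamma^{\pm1}$ on any set of lamps at cost $CJk$. A sweep of length $Ck$ puts a given letter on all lamps of the block. Conjugating by such sweeps preserves triviality in the other blocks. Hence, at cost $CJk$, we can place on any set of lamps any conjugate of $\gamma^{\pm1}$ by a word of bounded length. It remains to write each even word of length $l$ as a product of at most $Cl$ such conjugates.

Even words form the commutator subgroup of the free product of the groups $\langle s_i\rangle$. This subgroup has finite index, so it is finitely generated and undistorted. It is therefore enough to express each commutator $[s,s']$ of two letters as a bounded product.

The matrix $\gamma$ is a $3$-cycle and normally generates $\SL_3(\Z)$. Indeed, modulo its normal closure the elementary matrices $E_{12}$ and $E_{23}$ agree, so $E_{13}=[E_{12},E_{23}]$ is trivial. This settles the case where $s$ or $s'$ is a cursor or gate letter. If both lie in $P$, then
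$$[s,s']=\big[[s,s_1],[s',s_2]\big],$$
because the cells $1,s_1,s_2$ are distinct. This reduces to the previous case.
\end{proof}

Fix $n\ge1$ again. Call a block \textbf{active} if $\rho\ge d/q^9$. Only finitely many blocks are active. For each block put
$$a_x=k\sum_g\|\lambda_{x,g}\|.$$
Let $a^*,V^*,Z^*$ be the maxima of $a_x,V_x,Z_x$ over $x$, and define the \textbf{error} of the block by
\begin{align*}
\err={}&\frac1k\sum_x(a_x-f(n))_++(a^*-12f(n))_++\eta a^*\\
&+qkV^*+J|P|k\min(M,\,Z^*+1+\rho/k).
\end{align*}

\begin{theorem}\label{t:upper}
For every $\theta\in(0,1)$,
$$|X_n|\le(1+\theta)f(n)+C(\rho+1)+\frac C\theta\sum_{\mathrm{active}}\err .$$
\end{theorem}
\begin{proof}
Let $v$ be the element of $\Z\times\prod(\Gamma\wr\Z/k)$ that has $\lambda_{x,g}$ in the main register of cell $g$ of lamp $x$, in every active block, and is trivial otherwise. We construct $v$ as a commutator $wzw^{-1}z^{-1}$ in $G$, and then show that $v^{-1}X_n$ is short.

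\emph{The word $w$.} The head moves from $0$ to an integer $N$, chosen below. Each step is the single generator that presses both slow letters and then applies $t$. Further factors will be inserted between these steps.

For each active block, divide the steps into consecutive \emph{slots} of length $qk$. In a slot every lamp passes every mark $q$ times. Suppose that during a slot the cursor of lamp $x$ is at cell $g$.
\begin{itemize}
\item If the selector of this cell is at $y_\lambda$, the main register is multiplied by $\pm qr_\lambda\in W$, whichever fast letters are pressed.
\item If the selector is at $y'_\lambda$, and each fast letter is pressed whenever $x$ passes its mark, the main register is multiplied by $\pm12qr_\lambda$.
\item If the selector is at $1$, the main register is unchanged.
\end{itemize}
In the first two cases the sign depends only on $x$ and on the case. We can reverse it by using $-\lambda$ in place of $\lambda$.

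Call lamp $x$ \emph{heavy} if $a_x>(1+\theta)f(n)$, and \emph{light} otherwise. The cursor of each lamp makes a closed tour of its $V_x$ visited cells, with at most $2V_x$ moves, spending an idle slot on each move. At a cell with $\lambda=\lambda_{x,g}\ne0$ it stops to write $\frac12\ell(\lambda)r_\lambda$ in the main register, and then returns the selector to $1$. A light lamp uses the first method above, which takes $\ell(\lambda)/(2q)$ slots. A heavy lamp uses the second, which takes $\ell(\lambda)/(24q)$ slots. As $\ell(\lambda)\le\|\lambda\|+24q$, the total number of slots needed by lamp $x$ is at most
\begin{equation}\label{e:slots}
\frac{a_x}{2qk}+CV_x\quad\text{if it is light},\qquad\frac{a_x}{24qk}+CV_x\quad\text{if it is heavy}.
\end{equation}

All cursor and selector moves of a block are made at the boundaries of its slots, using Lemma \ref{l:pure}. They do not affect other blocks. At each position of the head, we press a fast letter once if at least one heavy lamp in some active block requires it, and not at all otherwise. These requirements never conflict: during a slot, a main register either ignores fast letters or requires every fast letter that it passes.

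Let $N$ be the least common multiple of the active cycle lengths, times the least integer for which all tours are finished after $N$ steps. The cycle lengths are powers of two, so \eqref{e:slots} gives
$$2N\le(1+\theta)f(n)+C\sum_{\mathrm{active}}\err .$$

By \eqref{e:q}, each slot boundary of a block costs at most $CJkm\log q\le C\eta qk$. By \eqref{e:slots}, these insertions cost at most $C\eta(a^*+qkV^*)\le C\err$ for the block.

A heavy lamp requires $\ell(\lambda)$ fast presses to write $\frac12\ell(\lambda)r_\lambda$. In all it requires at most
$$\frac{a_x}k+24qV_x\le\frac2{\theta k}(a_x-f(n))+24qV^*$$
of them. The sum over the heavy lamps of the block is at most $C\err/\theta$. Altogether,
\begin{equation}\label{e:w}
2|w|\le(1+\theta)f(n)+\frac C\theta\sum_{\mathrm{active}}\err .
\end{equation}

\emph{The commutator.} Let $z$ have the entry $\iota$ in the main register of every visited cell of every active block, and be trivial otherwise. Lemma \ref{l:pure} and \eqref{e:q} give
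$$|z|\le\sum_{\mathrm{active}}CJkmV^*\le C\sum_{\mathrm{active}}\err .$$
In an active block, $w$ has trivial shift, cursors and selectors. So $wzw^{-1}z^{-1}$ can be computed register by register. It is trivial wherever $z$ is trivial. In the remaining registers it is twice the vector written by $w$, which is $\lambda_{x,g}$. In an inactive block it is trivial because $z$ is. Hence $wzw^{-1}z^{-1}=v$, and the lamps of $v$ lie in $[\Gamma,\Gamma]$.

\emph{The remainder.} Let $\bar X$ be a word of length at most $C(\rho+1)$ with the following properties. Its head stays in the range of the head of the walk and ends where that head ends. At each position it presses, once each, exactly the letters that the walk pressed there an odd number of times.

In an inactive block no lamp meets two marks, so $\bar X$ agrees with $X_n$ there. In an active block every lamp of $X_n\bar X^{-1}$ is an even word. Thus $v^{-1}X_n\bar X^{-1}$ has head $0$, is trivial in inactive blocks, and has lamps in $[\Gamma,\Gamma]$ in active blocks.

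In $v^{-1}X_n$, a clean cell of an active block contains only an element of $Q$ in its main register. So lamp $x$ of $v^{-1}X_n$ has length at most $CmV_x+|P|Z_x$. Each lamp of $\bar X$ has length at most $C(1+\rho/k)$, and the diameter of $\Gamma$ is at most $CM|P|$. Lemmas \ref{l:even} and \ref{l:pure} now give
$$|v^{-1}X_n\bar X^{-1}|\le\sum_{\mathrm{active}}CJk\Big(mV^*+|P|\min(M,Z^*+1+\rho/k)\Big)\le C\sum_{\mathrm{active}}\err .$$
Together with \eqref{e:w} and the bounds on $|z|$ and $|\bar X|$, this proves the theorem.
\end{proof}

\begin{proposition}\label{p:error}
For every block and every $n\ge1$ we have $\err\le\Psi_0D$ and
$$\ev[\err;\,\mathrm{active}]\le\zeta D\min\big(n/T,\,(n/T)^{\delta/2}\big)+\Psi\min(k,\,n/k).$$
\end{proposition}
\begin{proof}
By the definition of the norm and \eqref{e:runs},
\begin{equation}\label{e:a}
a_x\le D,\qquad a_x\le kuR_x,\qquad a_x\le\frac1M\sum_gf(\lceil\Theta\tau_{x,g}\rceil).
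\end{equation}
Since $V^*\le M$ and $kM\le\sigma T\le4AD$, we get $\err\le\Psi_0D$.

Suppose $n\le k^2$. Then Lemma \ref{l:counts} gives $\err\le\Psi k\xi$ and $\|\xi\|_2\le\Psi$. By the fourth moment bound on $\rho$, the block is active with probability at most $\Psi n^2/k^4$. The Cauchy--Schwarz inequality gives $\ev[\err;\mathrm{active}]\le\Psi n/k$.

Suppose now $n\ge k^2$. We bound the five terms of $\err$ in order, using $ku\cdot\alpha n/(dk)=\sigma n$.

\emph{First term.} For $n\le T/A$, its expectation is at most $C\eta\sigma n+\Psi\sqrt n$ by \eqref{e:a}, \eqref{e:sigma2} and Lemma \ref{l:counts}. For $T/A\le n\le AT$, its expectation is at most $CC_f\eta^\delta\sigma n$ by \eqref{e:a}, \eqref{e:clockf} and \eqref{e:sigma2}. For $n\ge AT$ it vanishes, since $a_x\le D\le f(n)$.

\emph{Second term.} For all $n$ we have $a^*\le8\sigma n+ku\xi$. For $n\le T/A$ this is at most $8f(n)+ku\xi$. For $n\ge T/A$, the last bound in \eqref{e:a}, with \eqref{e:basic}, \eqref{e:runs} and \eqref{e:sigma2}, gives
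$$a_x\le\Big(3+\frac{\Theta R_x}{Mn}\Big)f(n)\le\Big(11+\frac{dk\xi}{\alpha n}\Big)f(n)\le11f(n)+3ku\xi .$$
So the second term is at most $3ku\xi$.

\emph{Third and fourth terms.} Their sum is at most
$$\eta\min(D,8\sigma n)+q\min(kM,Cn/d)+\Psi k\xi\le C\eta\sigma\min(T,n)+\Psi k\xi .$$
Here we used $q/u\le1/q\le\eta$.

\emph{Fifth term.} This is at most $\Psi_0(n/k+k\xi)$, and $n/k\le C\sigma n/K$.

Recall that $\sigma\le4AD/T$ and $k\ev\xi\le\Psi\sqrt n$. For $\eta$ small in terms of $f,\eps,\zeta$, we conclude that
$$\ev\err\le\frac\zeta2D\min(n/T,1)+\Psi_0\frac{Dn}{KT}+\Psi\sqrt n .$$
The last term is at most $Dn/(KT)+\Psi^2KT/D$, and $T/D\le CAk$. Combining this with $\err\le\Psi_0D$, and enlarging the constants, we get
$$\ev\err\le\frac\zeta2D\min(n/T,1)+\Psi_0D\min\Big(\frac n{KT},1\Big)+\Psi k .$$
Finally, $\min(y/K,1)\le K^{-\delta/2}\min(y,y^{\delta/2})$ for $y>0$. Since $\Psi_0$ does not depend on $K$, a large $K$ gives the claim.
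\end{proof}

\section{Choosing the blocks}\label{s:choice}

For an integer $l\ge10$, let $\eps=1/l$ and consider the grid $\{\lceil(1+\eps)^i\rceil:i\ge0\}$. Call $f(T)/T$ the \textbf{slope} of $T$. Divide the grid into \textbf{classes} according to the integer part of $\log_{1+\eps}(f(T)/T)$. Each class is finite, because the slope tends to $0$.

Let $\mathcal T_l$ be the set of grid points that are at least $\eps$ times the largest element of their class. The number of $T\in\mathcal T_l$ in a dyadic interval is bounded in terms of $l$. So is the number of $T\in\mathcal T_l$ whose slope is in a dyadic interval.

\begin{lemma}\label{l:sum}
There is a constant $C_{f,l}$ such that for all $n\ge1$,
$$\sum_{T\in\mathcal T_l}f(T)\min\big(n/T,(n/T)^{\delta/2}\big)\le C_{f,l}\,f(n).$$
\end{lemma}
\begin{proof}
For $T\ge n$, the term is $n$ times the slope of $T$, and this slope is at most $3f(n)/n$. Sum over dyadic intervals of slopes. For $T<n$, the term is at most $C_f(T/n)^{\delta/2}f(n)$ by \eqref{e:power}. Sum over dyadic intervals of times.
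\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Clearly (iii) implies (i), and (i) implies (ii) by Lemma \ref{l:necessary}. Assume (ii). The hypotheses are invariant under $\sim$, so we may assume that $f$ itself is metric.

\emph{The family.} We will choose numbers $\varsigma_l$ decreasing to $0$. The blocks of level $l\ge10$ have $\eps=1/l$ and $\zeta=2^{-l}/C_{f,l}$. There is one for every $T\in\mathcal T_l$ with slope in $[\varsigma_{l+1}/100,\varsigma_l]$. All blocks of one level have the same $J,\eta,q,K$.

If two blocks of level $l$ have the same $k$, their values of $\sigma$ are within a factor $2$. By \eqref{e:sigma}, their slopes are within a factor $24A$. So at most $J'$ blocks of level $l$ share any given $k$, where $J'$ depends only on $f$ and $l$. Set $J=100\cdot4^lJ'$, and then fix $\eta,q,K$.

By taking $\varsigma_l$ small, we make all $T$, $k$ and $d/q^9$ of level $l$ as large as we wish. In particular the results of the preceding sections apply. We also arrange that $d/q^9\ge l$, and that every $n$ of slope at most $\varsigma_l$ is at least $l$.

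For the blocks of level $l$ with a given $k$, choose the ratios $\Delta/k$ in the interval $[0.4+4^{-l},\,0.4+2\cdot4^{-l}]$, at least $1/J$ apart. This interval is at distance at least $4^{-l}/2$ from those of the other levels. The family is therefore admissible.

\emph{The upper bound.} Let $k_0$ be the smallest $k$ of level $l$. Summing over that level,
$$\sum\Psi\min(k,n/k)\le C\Psi J'\min(\sqrt n,\,n/k_0).$$
Since $f(n)/\sqrt n\to\infty$, a sufficiently small $\varsigma_l$ makes this at most $2^{-l}f(n)$ for all $n\ge1$. This is the last requirement on $\varsigma_l$.

By Proposition \ref{p:error} and Lemma \ref{l:sum}, level $l$ contributes at most $2^{1-l}f(n)$ to $\ev\sum_{\mathrm{active}}\err$. Each level has finitely many blocks, so its contribution is also bounded in $n$. By dominated convergence, $\ev\sum_{\mathrm{active}}\err=o(f(n))$. Also $\ev\rho\le C\sqrt n=o(f(n))$. Since $\theta$ in Theorem \ref{t:upper} is arbitrary,
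\begin{equation}\label{e:final}
\ev(|X_n|-f(n))_+=o(f(n)).
\end{equation}

\emph{The lower bound.} For large $n$, define $l$ by $\varsigma_{l+1}/10<f(n)/n\le\varsigma_l/10$. Then $\eps=1/l\to0$ as $n\to\infty$. Let $n'$ be a point of the grid of level $l$ in $[n,(1+2\eps)n]$. Its slope is within a factor $4$ of the slope of $n$. So its entire class has slopes in $[\varsigma_{l+1}/100,\varsigma_l]$.

If $n'\in\mathcal T_l$, Proposition \ref{p:lower} gives $L(n')\ge(1-4\eps)f(n')$. Otherwise, the largest element $T$ of the class of $n'$ is a target time, and $T>n'/\eps$. In that case Lemma \ref{l:necessary}, \eqref{e:basic} and Proposition \ref{p:lower} give
$$L(n')+1\ge\frac{L(T)}{T/n'+2}\ge\frac{1-4\eps}{1+2\eps}\cdot\frac{f(T)}T\,n'\ge(1-7\eps)f(n').$$

By \eqref{e:final} we have $L=O(f)$. So \eqref{e:basic} and \eqref{e:power} show that both $|f(n')-f(n)|$ and $|L(n')-L(n)|$ are $O(\eps^\delta f(n)+1)$. Hence $L(n)\ge(1-o(1))f(n)$. With \eqref{e:final}, this gives $\ev\big||X_n|-f(n)\big|=o(f(n))$, which is (iii).
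\end{proof}

\begin{proof}[Proof of Corollaries \ref{c:regular} and \ref{c:halving}]
In Corollary \ref{c:regular}, $f$ is nondecreasing and subadditive, hence metric. It also satisfies $f(2n)\ge\sqrt2f(n)$, so Theorem \ref{t:main} applies.

For Corollary \ref{c:halving}, let $\phi(x)$ equal $x$ on $[0,2]$, $4-x$ on $[2,3]$, and $1$ on $[3,\infty)$. Take an integer $R$ with $R^{1-\beta}\ge4$, and put
$$f(n)=\sup_{i\ge0}R^{\beta i}\phi(n/R^i).$$
This function is metric by Lemma \ref{l:bump}. It is of order $n^\beta$, so Theorem \ref{t:main} applies. We have $f(2R^i)=2R^{\beta i}$ and $f(4R^i)=R^{\beta i}$, while $f(2n)\ge f(n)/2$ for every $n$.
\end{proof}

\section{Open questions}\label{s:open}

The function in Theorem \ref{t:plateau} doubles within a time interval of length $o(n)$. Such abrupt changes may be the only reason that Theorem \ref{t:main} needs a growth assumption.

\begin{question}
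Does Theorem \ref{t:main} remain true if \eqref{e:growth} is replaced by the assumption that $f(n')/f(n)\to1$ whenever $n\to\infty$ and $n'/n\to1$?
\end{question}

Our error terms include a multiple of $\sqrt n$, so the exactly diffusive case is not covered.

\begin{question}
For which bounded functions $h$ is there a random walk on an infinite group with $\ev|X_n|\sim h(n)\sqrt n$?
\end{question}

Finally, the construction does not address the conjecture of \cite{AV} that the speed exponents of finitely presented groups are dense in $[1/2,1]$.

\end{document}
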